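\documentclass[12pt,letterpaper,leqno]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{fullpage}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\frakp}{\mathfrak{p}}
\newcommand{\bm}{\mathbf{m}}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\Norm}{Norm}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
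\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\ST}{ST}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sym}{Sym}

\title{An effective Sato--Tate theorem over CM fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E$ be an elliptic curve without complex multiplication over an imaginary CM field. We prove unconditionally that the Frobenius angles of $E$ at primes of norm at most $x$ follow the Sato--Tate law with discrepancy $O((\log\log x)^{-1/13})$, and we prove a similar bound for the joint distribution of two curves. The Riemann hypothesis for automorphic $L$-functions removes one logarithm. The symmetric powers of $E$ are in general only known to be potentially automorphic. We bound the degrees and discriminants of many fields over which they become automorphic, and we return to the ground field by an orthogonality argument in place of Brauer induction.
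\end{abstract}

\subjclass[2020]{11G05, 11F80, 11R44}

\maketitle

Let $E$ be an elliptic curve without complex multiplication over a number field $K$. At a prime $\frakp$ of good reduction, write its Frobenius trace as $2\Norm(\frakp)^{1/2}\cos\theta_\frakp$ with $\theta_\frakp\in[0,\pi]$. The Sato--Tate conjecture asserts that for each interval $I\subseteq[0,\pi]$,
\[
\#\{\frakp : \Norm(\frakp)\le x,\ \theta_\frakp\in I\} = (\mu_{\ST}(I)+o(1))\Li(x)
\qquad \left(d\mu_{\ST} = \frac{2}{\pi}\sin^2\theta\,d\theta\right).
\]
Kumar Murty \cite{murty} replaced the $o(1)$ by a negative power of $x$, assuming that the symmetric power $L$-functions of $E$ are entire, have the expected functional equations, and satisfy the Riemann hypothesis. Bucur and Kedlaya \cite{bk} carried his method over to other motives under analogous hypotheses. In particular they treated a pair of curves, and bounded the first prime at which the two traces have opposite sign. For later conditional results, see \cite{cps, bfk, amri}.

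The natural goal is to have an error term, free of hypotheses, wherever the conjecture itself is a theorem. Over $\QQ$ this was achieved by Thorner \cite{thorner}, with relative error $O(\log\log x/\sqrt{\log x})$. His proof rests on the automorphy of all symmetric powers, which Newton and Thorne have established for Hilbert modular forms as well \cite{nt}.

Over an imaginary CM field, such as $\QQ(i)$, the conjecture was proved in \cite{acc}; see also \cite{bcgnt}. That proof shows that $\Sym^m E$ becomes automorphic over some extension of $K$. The extension depends on $m$, and is supplied by a theorem of Moret-Bailly \cite{mb} with no bound on its size. Brauer induction then expresses $L(s,\Sym^m E)$ as a quotient of entire functions, with no control on its zeros and poles as $m$ grows. Modularity of $E$ itself does not repair this, since it gives access to only finitely many $m$. To our knowledge, no rate of convergence was known over these fields, even under the Riemann hypothesis for all automorphic $L$-functions.

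The first aim of this paper is to supply one. For every elliptic curve without complex multiplication over every imaginary CM field, we prove that
\[
\#\{\frakp : \Norm(\frakp)\le x,\ \theta_\frakp\in I\} = \left(\mu_{\ST}(I)+O\big((\log\log x)^{-1/13}\big)\right)\Li(x),
\]
uniformly in $I$. For two geometrically nonisogenous curves we prove the joint law with exponent $1/19$. Under the Riemann hypothesis for automorphic $L$-functions, $\log\log x$ may be replaced by $\log x$ (Corollary~\ref{C:rate}). These statements follow from a bound that is explicit in the conductors (Theorem~\ref{T:main}). At no point do we assume that $L(s,\Sym^m E)$ is holomorphic over $K$. The rate is much weaker than what is known over $\QQ$; we locate the loss in \S\ref{sec:notes}.

The second aim, and the main step, is to make potential automorphy effective. We show that the first $n$ symmetric powers of $E$ become automorphic over many CM fields $F$ with
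\[
\log\log|\disc F| = O(n^{12}\log 2n)
\]
(Theorems~\ref{T:fields} and~\ref{T:automorphy}). The passage between primes through a twisted modular curve is Taylor's method, as used in \cite[\S 7]{acc}. As in \cite{mb}, we find a point on that curve by approximating a well-chosen section of a line bundle at finitely many places. The difficulty lies at the real places, where we need a quantitative form of Scheiderer's theorem \cite{scheiderer} that linear systems of large degree contain totally real divisors. Lower bounds in that problem are studied in \cite{bkp}. Our estimates are in the spirit of the bounds for Green functions and Jacobi inversion in \cite{ec}. Potential modularity has been put to effective use in a different direction by Alp\"oge \cite{alpoge}.

Brauer induction would require the Galois closure of $F$, at the cost of another exponential. We avoid it. Counting primes of $F$ amounts to counting primes of $K$ with a weight, and a variance computation shows that the average of these weights over many fields $F$ is nearly constant. To exclude exceptional zeros of Dedekind zeta functions in that computation, we quote the zero-free half-plane proved in the recent preprints \cite{ct, liu}, which build on \cite{openai}. Without those preprints, the unconditional bounds hold with one more logarithm (Remark~\ref{R:stark}).

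Throughout, $C$ and $c$ denote positive constants whose values may change from line to line. In \S\ref{sec:real} they and the implied constants depend only on the set $B$. Afterwards they depend only on $K$, unless we say otherwise.

\section{Totally real divisors on covers of the line}\label{sec:real}

We first construct totally real divisors of controlled degree on a cover of $\PP^1$ with fixed branch locus.

Fix a finite set $B\subset\CC\setminus\RR$ stable under conjugation. Let $\Gamma$ be the complement in $\PP^1(\CC)$ of small disjoint open discs around the points of $B\cup\{\infty\}$, chosen so that $0\in\Gamma$. Fix finitely many smooth loops in $\Gamma$ generating $\pi_1(\PP^1(\CC)\setminus B,0)$. Fix $\delta\in(0,1)$ such that the distance from $\Gamma$ to $B$ exceeds $5\delta$.

Let $Y$ be a smooth, projective, geometrically connected curve over $\RR$ of genus $g\ge1$. Let $u:Y\to\PP^1$ be a map of degree $D$, defined over $\RR$ and unramified outside $B$; then $g=O(D)$. Assume that $Y$ has a real point above $0$. Let $w\ge1$ be such that any two points of $u^{-1}(0)$ are joined by the lift of a word of length at most $w$ in our loops and their inverses.

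Put $H=u^*(\infty)$. We view a section of $\cO(eH)$ as a rational function $s$, and set
\[
\|s\| = \sup_{Y(\CC)} \frac{|s|}{(1+|u|^2)^{e/2}}.
\]
A nonzero section has $eD$ zeros. A \emph{sheet} is a component of the preimage of the disc $|u|\le4\delta$. We identify each sheet with that disc.

\begin{lemma}\label{L:lower}
Let $e\ge1$, and let $s$ be a nonzero section of $\cO(eH)$ over $\CC$. On any sheet, for $|t|\le\delta$,
\[
\log|s(t)| \ge \log\|s\| - CeDw + \sum_z \log|t-z|,
\]
where $z$ runs with multiplicity over the zeros of $s$ on that sheet with $|z|<3\delta$.
\end{lemma}

\begin{proof}
Assume $\|s\|=1$, and put $h=\log|s|-\frac e2\log(1+|u|^2)$. The Laplacian of $h$ is the difference of two positive measures on $Y(\CC)$, each of mass $2\pi eD$. Fix a smooth radial probability measure on the disc of radius $\delta$. For a point $P$ above $\Gamma$, let $\kappa_P$ be its translate centered at $P$, taken in the local coordinate $u$, and put $\bar h(P)=\int h\,d\kappa_P$.

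Let $V$ be the coordinate disc of radius $4\delta$ about $P$, and let $P'\in V$ lie above $\Gamma$ and within $\delta$ of $P$. We claim that
\begin{equation}\label{eq:step}
|\bar h(P)-\bar h(P')|\le CeD.
\end{equation}
Let $\varphi$ be a smooth function on $Y(\CC)$ with Laplacian $\kappa_P-\kappa_{P'}$. By the Poincar\'e inequality on $V$,
\[
\int_{Y(\CC)}|\nabla\varphi|^2 = -\int\varphi\,d(\kappa_P-\kappa_{P'}) \le C\left(\int_V|\nabla\varphi|^2\right)^{1/2},
\]
so the left side is $O(1)$. Interior estimates on $V$ now show that $\varphi$ has oscillation $O(1)$ on the concentric disc of radius $3\delta$. Outside that disc $\varphi$ is harmonic, so its oscillation on all of $Y(\CC)$ is $O(1)$. Since $\bar h(P)-\bar h(P')$ is the integral of $\varphi$ against the Laplacian of $h$, we get \eqref{eq:step}.

Apply the maximum principle to $s$ above the discs around $B$, and to $s/u^e$ above the disc around $\infty$. This gives a point $P$ above $\Gamma$ with $h(P)\ge-Ce$. As $\log|s|$ is subharmonic, also $\bar h(P)\ge-Ce$. Any two points above $\Gamma$ are linked by $O(w)$ steps of the kind in \eqref{eq:step}. Hence $\bar h\ge-CeDw$ at the center of every sheet, and every sheet contains a point $t_0$ with $|t_0|\le\delta$ and $\log|s(t_0)|\ge-CeDw$.

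On the given sheet, write $s(t)=s_1(t)\prod_z(t-z)$. There are at most $eD$ factors, so $\log|s_1(t_0)|\ge-CeDw$. Likewise $\log|s_1|\le CeD$ on $|t|=4\delta$, and hence inside this circle. The function $\log|s_1|$ is harmonic for $|t|<3\delta$. Harnack's inequality gives $\log|s_1(t)|\ge-CeDw$ for $|t|\le\delta$.
\end{proof}

\begin{prop}\label{P:real}
There is a constant $C_1\ge1$ with the following property. Let $e\ge\exp(C_1Dw)$ be a multiple of $2g$, and put $d=eD$. Then there is a real section $s$ of $\cO(eH)$ with $\|s\|=1$ such that every real section $s'$ with $\|s'-s\|\le d^{-Cd}$ has $d$ distinct real zeros, all on one sheet.
\end{prop}

\begin{proof}
We work on a sheet centered at a real point. Its points with real coordinate are real points of $Y$.

Take a basis $f_1\,du,\dots,f_g\,du$ of the holomorphic differentials defined over $\RR$. Choose $t_1,\dots,t_g\in[-\delta/2,\delta/2]$ to maximize $|\det f_i(t_j)|$; the maximum is nonzero. Change the basis so that $(f_i(t_j))$ is the identity matrix. By maximality, $|f_i|\le1$ on $[-\delta/2,\delta/2]$.

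The function $s_i=f_i\prod_{b\in B}(u-b)$ is a section of $\cO(\#B\cdot H)$. Averaging Lemma~\ref{L:lower} over $t\in[-\delta/2,\delta/2]$ gives $\|s_i\|\le\exp(CDw)$. This bounds $f_i$ on the sheets and above $\Gamma$. The group $H_1(Y(\CC),\ZZ)$ is generated by closed lifts of words of length at most $2w+1$. We can therefore choose $A=\exp(CDw)\ge\max\{g,1/\delta\}$ so that $|f_i'|\le A$ on $[-\delta,\delta]$, and so that the period lattice $\Lambda\subset\CC^g$ is generated by vectors of supremum norm at most $A$. The bound on $f_i'$ implies $|t_i-t_j|\ge1/A$ for $i\ne j$.

The lattice $\Lambda$ is stable under conjugation. As $\lambda$ runs over its generators, the vectors $\lambda+\bar\lambda$ span $\RR^g$. Consequently every cube of radius $A^2$ in $\RR^g$ surjects onto the subgroup $J^0=\RR^g/(\Lambda\cap\RR^g)$ of the Jacobian $\CC^g/\Lambda$. Twice any real divisor class of degree $0$ lies in $J^0$.

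Put $q=d/g$ and $\eta=1/(8A^2)$. Both $e$ and $q$ are even, so the class of $eH-q\sum_j[t_j]$ lies in $J^0$. For $y\in[-\eta,\eta]^g$, define
\[
Z_y=\sum_{j=1}^g\sum_{a=0}^{q-1}\,[t_j+y_j+a\eta/q],
\qquad
\Phi_i(y)=\frac1q\sum_{j=1}^g\sum_{a=0}^{q-1}\int_{t_j}^{t_j+y_j+a\eta/q}f_i\,du.
\]
The class of $Z_y-q\sum_j[t_j]$ is $q\Phi(y)$. Each entry of the derivative of $\Phi$ is within $2\eta A\le1/(4g)$ of the corresponding entry of the identity matrix. By the contraction principle, the image of $\Phi$ contains the cube of radius $\eta/2$ about $\Phi(0)$. If $C_1$ is large, then $q\eta/2\ge A^2$, so $q\Phi$ surjects onto $J^0$. Thus some $Z_y$ is linearly equivalent to $eH$.

Let $s$ be a real section with divisor $Z_y$ and $\|s\|=1$. Its zeros are simple, are at least $\eta/q$ apart, and lie in $[-3\delta/4,3\delta/4]$. For each zero $z$, the two values $s(z\pm\eta/(3q))$ have opposite signs. By Lemma~\ref{L:lower}, they have absolute value at least $d^{-Cd}$. After enlarging $C$, any $s'$ as in the statement has the same signs at these points. It therefore vanishes in each of $d$ disjoint real intervals.
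\end{proof}

\section{Totally real points and twisted modular curves}\label{sec:fields}

We next produce the fields over which automorphy will be proved. The following notation remains in force for the rest of the paper.

Let $K$ be an imaginary CM field, with maximal totally real subfield $k$ and Galois closure $\hat K$ over $\QQ$. Let $r\in\{1,2\}$. Let $E_1,\dots,E_r$ be elliptic curves over $K$ without complex multiplication, not isogenous over $\overline\QQ$ if $r=2$. Let $N$ be the product of the absolute norms of their conductors. Using Hilbert irreducibility, fix once and for all an elliptic curve $E_0/\QQ$ with $j$-invariant $j_0\in\ZZ$ and with surjective mod $5$ representation. It has no complex multiplication.

\begin{defn}\label{D:admissible}
For an integer $n\ge1$, a product $M=\ell_0\cdots\ell_r$ of distinct primes is \emph{$n$-admissible} if the following conditions hold for $i=0,\dots,r$.
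\begin{enumerate}
\item[(a)] We have $\ell_i>20n+2[\hat K:\QQ]$.
\item[(b)] Both $E_0$ and $E_i$ have good ordinary reduction at all primes of $K$ above $\ell_i$.
\item[(c)] The image of $G_K$ acting on $E_i[\ell_i]$ contains $\SL_2(\FF_{\ell_i})$.
\end{enumerate}
\end{defn}

\begin{lemma}\label{L:admissible}
There is an $n$-admissible $M$ with $M=O(n^{r+1})$, where the implied constant depends on $K$ and the curves.
\end{lemma}

\begin{proof}
Condition (c) holds for all large primes by Serre's theorem \cite{serre72}. Suppose that a large prime $\ell$ splits completely in $K(E_0[3],\dots,E_r[3])$. Then the Frobenius traces at primes above $\ell$ are congruent to $2$ modulo $3$ and have absolute value at most $2\sqrt\ell$, so (b) holds. By the Chebotarev density theorem, $[y,2y]$ contains three such primes for all large $y$.
\end{proof}

\begin{theorem}\label{T:fields}
Let $M$ be $n$-admissible. There exist an integer $d$ with
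\[
\exp(M^5)\le d\le\exp(CM^6\log M)
\]
and a set $\mathcal F$ of at least $d/5$ CM extensions $F/K$ of degree $d$, with the following properties.
\begin{enumerate}
\item[(a)] We have $\log|\disc F|\le d^C\log2N$.
\item[(b)] The Galois closure of $F/K$ has group $S_d$. For distinct $F,F'\in\mathcal F$, the algebra $F\otimes_KF'$ is a field.
\item[(c)] There is an elliptic curve $E'/F$ with $E'[\ell_i]\cong E_i[\ell_i]$ as $G_F$-modules for $i=0,\dots,r$, and with $j(E')\equiv j_0$ modulo every prime of $F$ dividing $M$.
\end{enumerate}
\end{theorem}

The proof occupies the rest of this section. Let $X/K$ be the compactified moduli space of elliptic curves $E'$ equipped with symplectic isomorphisms $E_i[\ell_i]\cong E'[\ell_i]$ for $i=0,\dots,r$. Over $K(E_0[\ell_0],\dots,E_r[\ell_r])$ it becomes the connected modular curve $X(M)$, compatibly with the map $j$.

Fix a nonzero $\alpha\in\cO_K$ with $\bar\alpha=-\alpha$, and map $X$ to $\PP^1_K$ by
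\begin{equation}\label{eq:u}
u=\alpha+\frac1{j-j_0}.
\end{equation}
The three branch points lie in $\alpha+\QQ$. Those of the conjugate curve $\overline X$ lie in $-\alpha+\QQ$. Thus the two sets are disjoint, and under every complex embedding their union $B$ avoids the real line.

Let $u:Y\to\PP^1_k$ be the Weil restriction of $X$ along $\PP^1_K\to\PP^1_k$, so that $Y_K=X\times_{\PP^1}\overline X$. For a totally real field $F^+\supseteq k$, a point of $Y(F^+)$ is a point of $X(F^+K)$ whose $u$-coordinate lies in $\PP^1(F^+)$. In the same way, $Y$ has real points above $u=0$ at every real place of $k$.

The covers $X$ and $\overline X$ are geometrically Galois and have disjoint branch loci. Hence $Y$ is smooth and geometrically connected. It has genus $g\ge1$ and degree
\[
D=(\#\SL_2(\ZZ/M\ZZ)/2)^2\in[M^5,M^6].
\]
Its monodromy is the reduction modulo $M$ of a fixed surjection from $\pi_1(\PP^1(\CC)\setminus B)$ to $\PSL_2(\ZZ)^2$. By Selberg's theorem, the congruence quotients of $\SL_2(\ZZ)$ form a family of expanders \cite[\S4.4]{lubotzky}, so they have diameter $O(\log M)$. The results of \S\ref{sec:real} therefore apply at each real place, with $w=O(\log M)$.

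Let $\mathcal Y$ be the normalization of $\PP^1_{\cO_k}$ in $Y$, and put $\cS_e=H^0(\mathcal Y,u^*\cO(1)^{\otimes e})$. This is the lattice of functions in $H^0(Y,\cO(eH))$ that are integral over $\cO_k[u]$.

\begin{lemma}\label{L:basis}
For $e\ge4$, the lattice $\cS_e$ contains a $\QQ$-basis of $H^0(Y,\cO(eH))$ whose members satisfy $\log\|s\|\le M^C\log2N$ at every real place.
\end{lemma}

\begin{proof}
Put $\zeta=\exp(2\pi i/M)$. The Eisenstein series of weight $1$ on $\Gamma(M)$ are spanned by
\[
G_{a,b}=c_{a,b}+\sum_{\substack{l,m\ge1\\ l\equiv a\ (M)}}\zeta^{bm}q^{lm/M}-\sum_{\substack{l,m\ge1\\ l\equiv-a\ (M)}}\zeta^{-bm}q^{lm/M}
\]
for nonzero $(a,b)\in(\ZZ/M\ZZ)^2$. Here $c_{a,b}=\frac12-\{a/M\}$ if $a\ne0$, and $c_{0,b}=\frac12(1+\zeta^b)/(1-\zeta^b)$. These series are permuted by $\SL_2(\ZZ)$ and by Galois conjugation of their coefficients. The series $2MG_{a,b}$ has coefficients in $\ZZ[\zeta]$, and is $O(M^4)$ on the standard fundamental domain.

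Consider the functions $f=\Delta^{-2}\prod_{i=1}^{24}2MG_{a_i,b_i}$, where $\Delta$ is the discriminant form. They are the roots of a monic polynomial over $\ZZ[j]$, and they all satisfy $|f|\le CM^{96}(1+|j|)^2$. Khuri-Makdisi \cite{khuri} has shown that for $M\ge3$, the algebra generated by the Eisenstein series of weight $1$ contains every modular form on $\Gamma(M)$ of weight at least $2$. Hence the $f$ span $H^0(X(M),j^*\cO(2))$.

Let $K'$ be the Galois closure over $k$ of $K(E_0[\ell_0],\dots,E_r[\ell_r])$. By \eqref{eq:u}, the functions $(u-\alpha)^2f$ span $H^0(X_{K'},u^*\cO(2))$. They are integral over $\cO_K[u]$, and under every embedding they are at most $CM^{96}(1+|u|^2)$ in absolute value. The same holds for the corresponding functions $(u+\alpha)^2f'$ on $\overline X$.

The degree of $u$ on $X$ exceeds the degree of the canonical class, so $H^1(X,u^*\cO(1))=0$. Thus the vector bundle $(u_*\cO_X)(2)$ is globally generated, and likewise for $\overline X$. Over $K$ we have $u_*\cO_Y=u_*\cO_X\otimes u_*\cO_{\overline X}$, and multiplication of sections of globally generated bundles on $\PP^1$ is surjective. So the products
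\[
u^i(u-\alpha)^2(u+\alpha)^2ff'\qquad(0\le i\le e-4)
\]
span $H^0(Y_{K'},\cO(eH))$.

The extension $K'/K$ has degree at most $M^8$ and is unramified outside $MN$. By \cite[\S1.3]{serre81}, $\log|\disc K'|\le M^C\log2N$. By Minkowski's second theorem, $K'$ has a $\QQ$-basis of algebraic integers whose conjugates are at most $|\disc K'|$ in absolute value. Multiply the products above by the members of this basis, and take traces to $k$. The resulting sections lie in $\cS_e$, span over $\QQ$, and satisfy the bound.
\end{proof}

Call a prime $v$ of $k$ \emph{good} if $\mathcal Y$ is smooth over $\cO_{k,v}$. The special fiber $Y_v$ is then geometrically connected of genus $g$. Outside a finite set depending only on $K$, every $v\nmid MN$ is good. Indeed, at such $v$ the curves $X$ and $\overline X$ are unramified twists of $X(M)$. They have smooth models, finite over $\PP^1$ and \'etale away from the closures of their branch points \cite{km}, and these closures are disjoint.

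\begin{lemma}\label{L:closed}
If $v$ is good and $a\ge Cg$, then every divisor class of degree $a$ on $Y_v$ contains a closed point.
\end{lemma}

\begin{proof}
Put $q=\Norm(v)$. The class number $h$ of $Y_v$ is at most $(\sqrt q+1)^{2g}\le q^{3g}$. By Weil's Riemann hypothesis for the unramified abelian $L$-functions of $Y_v$, the number of closed points in the class is $a^{-1}(q^a/h+O(gq^{a/2}))$. This is positive.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:fields}]
Take $C_1$ large enough for all real places. Let $e$ be the least multiple of $2g$ exceeding $\exp(C_1Dw)$, and put $d=eD$. This is even and satisfies the stated bounds. Choose three good primes $v_1,v_2,v_3\nmid M$ of norm at most $(MN)^C$, and a prime number $p\in(d/2,3d/4)$.

Let $a$ be an integer with $d/4\le a<d/2$. By Lemma~\ref{L:closed}, there are sections of $\cO(eH)$ on $Y_{v_1},Y_{v_2},Y_{v_3}$ whose divisors are sums of distinct closed points of degrees
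\[
(d),\qquad(p,d-p),\qquad(a,d-a)
\]
respectively. Since $d>2g-2$, we have $\cS_e/v\cS_e=H^0(Y_v,\cO(eH))$ for good $v$. So the elements of $\cS_e$ with these three reductions and with
\begin{equation}\label{eq:congruence}
s\equiv1\pmod{M\cS_e}
\end{equation}
contain a coset of $M\Norm(v_1v_2v_3)\cS_e$.

For each real place $\sigma$, let $s_\sigma$ be the section given by Proposition~\ref{P:real}. The lattice $\cS_e$ has rank $O(d)$. By Lemma~\ref{L:basis}, for any $T>0$ our coset contains a section $s$ with
\[
\|s-Ts_\sigma\|\le d\exp(M^C\log2N)
\]
at every $\sigma$. Take $\log T=d^C\log2N$ with $C$ large. Then at each real place, $s$ has $d$ real zeros with distinct finite $u$-coordinates.

The zero scheme of $s$ is \'etale at $v_1,v_2,v_3$, so its Galois group contains elements of the three cycle types above. In particular it contains a $d$-cycle, which is odd, and a $p$-cycle. By Jordan's theorem it is $S_d$. The zero scheme is thus a closed point with totally real residue field $F^+=k(u_0)$ of degree $d$ over $k$, where $u_0$ is its $u$-coordinate. Put $F=F^+K$, and let $\mathcal F$ be the set of fields obtained as $a$ varies.

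The number $u_0$ is a root of the polynomial $P=\Norm_{k(Y)/k(u)}(s)\in\cO_k[u]$, which has degree $d$. At each real place, $|P(u)|\le(2T)^D2^{d/2}$ on the unit circle, and this bounds the coefficients of $P$. The product of $u_0$ with the leading coefficient is an algebraic integer generating $F^+$ over $k$. Estimating its discriminant gives (a).

The permutation representation attached to $F^+/k$ is the sum of the trivial representation and an irreducible one. Different values of $a$ give nonisomorphic representations, as one sees at $v_3$. So the tensor product over $k$ of two of the fields $F^+$ is a field. These tensor products and the Galois closures are totally real, hence linearly disjoint from $K$. This proves (b).

Our point gives a point of $X(F)$. It is not a cusp, since $u_0\ne\alpha$, so it yields a curve $E'$ with the required torsion. By \eqref{eq:congruence}, $P\equiv1\pmod M$. Hence $u_0$ has negative valuation at every prime dividing $M$, and there $j(E')=j_0+1/(u_0-\alpha)$ is congruent to $j_0$. This proves (c).
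\end{proof}

\section{Potential automorphy and symmetric power $L$-functions}\label{sec:automorphy}

In this section we show that the fields of Theorem~\ref{T:fields} are fields of automorphy, and we record the analytic consequences.

Let $F$ be a CM field. For a regular algebraic cuspidal representation $\Pi$ of $\GL_{m+1}$ over $F$ and an isomorphism $\iota:\overline\QQ_\ell\to\CC$, let $r_\iota(\Pi)$ be the associated Galois representation, normalized as in \cite{acc}. For an elliptic curve $A/F$, let $\rho_{A,\ell}$ be the representation on its first $\ell$-adic cohomology. We say that $\Sym^mA$ is \emph{automorphic} if $\Sym^m\rho_{A,\ell}\cong r_\iota(\Pi)$ for some such $\Pi$ of weight $0$. The Frobenius polynomials are rational, so this does not depend on $\ell$ or $\iota$.

\begin{lemma}\label{L:local}
Suppose that $\Sym^mA$ is automorphic, with associated representation $\Pi$. Then at every place, the local parameter of $\Pi$ is the $m$-th symmetric power of the unitarily normalized parameter of $A$. If $A$ has good ordinary reduction above $\ell$, then $\Pi$ is $\iota$-ordinary.
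\end{lemma}

\begin{proof}
At a finite place, Varma's theorem \cite{varma} gives the first assertion up to the monodromy operator. If $A$ has potentially good reduction, the Frobenius eigenvalues have equal absolute values, so both monodromy operators vanish. If $A$ has potentially multiplicative reduction, the local component of $\Pi$ is generic and has the supercuspidal support of a twisted Steinberg representation, so it is that representation. At a complex place, the assertion follows from the weight and Clozel's purity lemma.

At a good ordinary place of norm $q$ above $\ell$, the local component is therefore unramified, and its algebraically normalized Satake parameters have the same valuations as $1,q,\dots,q^m$. This is the criterion for being $\iota$-ordinary in weight $0$; see \cite[Lemma~2.5]{thorne}.
\end{proof}

We use the following special case of the lifting theorem of Miagkov and Thorne \cite[Theorem~1.3]{mt}, which extends \cite[Theorem~6.1.2]{acc}. As noted in \cite[\S1]{mt}, its adequacy hypothesis follows from (b) and the bound on $\ell$.

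\begin{theorem}[Miagkov--Thorne]\label{T:lifting}
Let $A$ be an elliptic curve over an imaginary CM field $F$. Let $m\ge1$, let $\ell>2(m+2)$ be prime, and put $\rho=\Sym^m\rho_{A,\ell}$. Assume the following.
\begin{enumerate}
\item[(a)] The curve $A$ has potentially good ordinary reduction above $\ell$.
\item[(b)] The restriction of $\bar\rho$ to $G_{F(\zeta_\ell)}$ is absolutely irreducible.
\item[(c)] There is a prime $p\ne\ell$, split completely in $F$, such that at each place above $p$ the representation $\bar\rho$ is unramified and no two Frobenius eigenvalues have ratio $p$.
\item[(d)] There is $\sigma\in G_F\setminus G_{F(\zeta_\ell)}$ with $\bar\rho(\sigma)$ scalar.
\item[(e)] We have $\bar\rho\cong\overline{r_\iota(\pi)}$ for some $\iota$-ordinary regular algebraic cuspidal $\pi$.
\end{enumerate}
Then $\Sym^mA$ is automorphic.
\end{theorem}

\begin{theorem}\label{T:automorphy}
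With notation as in Theorem~\ref{T:fields}, $\Sym^mE_i$ is automorphic over every $F\in\mathcal F$ for $1\le m\le8n$ and $1\le i\le r$.
\end{theorem}

\begin{proof}
We first check (b), (c), (d) for $\Sym^m\bar\rho_{E_i,\ell}$ over $F$, where $0\le i\le r$ and $\ell=\ell_i$. Let $\tilde F$ be the Galois closure of $F/K$. The composition factors of the Galois group of $\tilde F(\zeta_\ell)/K$ are $A_d$ and cyclic groups, so none is $\PSL_2(\FF_\ell)$. It follows that $G_{F(\zeta_\ell)}$ still acts on $E_i[\ell]$ through all of $\SL_2(\FF_\ell)$. As $m<\ell$, this gives (b).

Let $\Omega$ be the Galois closure over $\QQ$ of the field cut out by the projective action of $G_F$ on $E_i[\ell]$. It is a compositum of Galois extensions of $\hat K$ with groups among $A_d$, $S_d$, $\PSL_2(\FF_\ell)$, $\PGL_2(\FF_\ell)$. Let $K_2$ be the compositum of their subextensions of degree at most $2$. The Galois group of $\Omega/K_2$ is a product of nonabelian simple groups. If $\zeta_\ell$ were in $\Omega$, it would therefore be in $K_2$. Then $[\hat K(\zeta_\ell):\hat K]\le2$, contrary to Definition~\ref{D:admissible}(a).

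So some $\sigma\in G_\Omega$ moves $\zeta_\ell$, which gives (d). For the same reason, infinitely many primes $p\not\equiv1\pmod\ell$ split completely in $\Omega$. The Frobenius elements above such $p$ act as scalars, which gives (c).

We next treat $E_0$. Let $F^+$ be the maximal totally real subfield of $F$. The image of $G_{F^+}$ on $E_0[5]$ contains every conjugate of complex conjugation in $\GL_2(\FF_5)$, so it contains $\SL_2(\FF_5)$. An elliptic curve over a totally real field is modular if its mod $5$ representation stays absolutely irreducible after adjoining $\zeta_5$ \cite[Theorem~3]{fls}. Hence $E_0$ is modular over $F^+$. By \cite[Theorem~A]{nt}, all its symmetric powers are cuspidal automorphic over $F^+$. Their quadratic base changes to $F$ are cuspidal, because the Galois representations remain irreducible. By Lemma~\ref{L:local}, they are ordinary at $\ell_0$.

Now let $E'/F$ be the curve in Theorem~\ref{T:fields}(c). As $j(E')\equiv j_0$, it has potentially good ordinary reduction at all primes dividing $M$. Since $E'[\ell_0]\cong E_0[\ell_0]$, Theorem~\ref{T:lifting} with $\ell=\ell_0$ shows that $\Sym^mE'$ is automorphic.

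Finally, let $i\ge1$. The module $E'[\ell_0]\cong E_0[\ell_0]$ is unramified above $\ell_i$, so the potentially good reduction of $E'$ there is good. By Lemma~\ref{L:local}, the representation attached to $\Sym^mE'$ is ordinary at $\ell_i$. Since $E'[\ell_i]\cong E_i[\ell_i]$, Theorem~\ref{T:lifting} with $\ell=\ell_i$ shows that $\Sym^mE_i$ is automorphic over $F$.
\end{proof}

For $\bm=(m_1,\dots,m_r)$, let $\chi_\bm$ be the character of the representation $\bigotimes_i\Sym^{m_i}$ of $\SU(2)^r$. Let $L_F(s,\chi_\bm)$ be the $L$-function of $\bigotimes_i\Sym^{m_i}E_i$ over $F$, normalized to have center $1/2$. We extend this notation multiplicatively to sums of characters.

Suppose that $F\in\mathcal F$ and that all $m_i\le8n$. By Theorem~\ref{T:automorphy} and Lemma~\ref{L:local}, $L_F(s,\chi_\bm)$ is a standard or Rankin--Selberg $L$-function. Its completion has order $1$ and satisfies the usual functional equation; see \cite[Chapter~5]{ik}. It is entire if $\bm\ne0$. Indeed, a pole would force $\Sym^m\rho_{E_1,\ell}\cong\Sym^m\rho_{E_2,\ell}$ over $F$ for some $m\ge1$. The theorems of Serre and Faltings would then make the curves geometrically isogenous.

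The local roots have absolute value at most $1$, the gamma factors have shifts $O(n)$, and the degree over $\QQ$ is at most $d^3$. At a prime $v$ of $F$, the conductor exponent is at most $\chi_\bm(1)$ times the largest conductor exponent of the $E_i$. The latter vanishes unless $v\mid N$, and is at most $2+3v(3)+6v(2)$ by \cite[Theorem~IV.10.4]{silverman}. Using Theorem~\ref{T:fields}(a), we can thus choose
\[
\cL_0=d^C\log2N
\]
so that the logarithm of the analytic conductor at height $t$ is at most $\cL_0\log(|t|+3)$. We take $C$ large enough that the same bound holds for a product of $O(n^2)$ of these functions, and for the zeta functions of the algebras $F\otimes_KF'$ with $F,F'\in\mathcal F$.

The next argument is of the type used by Hoffstein and Ramakrishnan \cite{hr} and by Thorner \cite{thorner}. It leaves no exceptional zero.

\begin{lemma}\label{L:zerofree}
Let $F\in\mathcal F$, and let $\bm\ne0$ with all $m_i\le n$. Then every nontrivial zero $\beta+i\gamma$ of $L_F(s,\chi_\bm)$ satisfies
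\[
\beta\le1-\frac{c}{\cL_0\log(|\gamma|+3)}.
\]
\end{lemma}

\begin{proof}
Put $\chi=\chi_\bm$, and choose $i$ with $m_i\ge1$. Let $\psi$ be the character of $\Sym^2$ on the $i$-th factor, unless this equals $\chi$, in which case use $\Sym^4$. Then $\chi(1+\psi)$ contains $\chi$ twice and does not contain the trivial character. Consider
\[
Z(s)=L_F\big(s,\chi^2+(1+\psi)^2\big)\,L_F\big(s+i\gamma,\chi(1+\psi)\big)\,L_F\big(s-i\gamma,\chi(1+\psi)\big).
\]
Only symmetric powers of degree at most $8n$ occur. The function $Z$ has a triple pole at $1$ and no other pole. As $\chi$ is real, $Z$ vanishes to order at least $4$ at $\beta$.

At a prime power $\mathfrak a$ coprime to $N$, the coefficient of $-Z'/Z$ is a positive multiple of $|\chi+(1+\psi)\Norm(\mathfrak a)^{i\gamma}|^2$, evaluated at the corresponding power of Frobenius. The primes dividing $N$ contribute $O(\cL_0)$ for $s>1$. The Hadamard factorization then gives
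\[
0\le\frac3{s-1}-\frac4{s-\beta}+C\cL_0\log(|\gamma|+3)\qquad(1<s\le2).
\]
Taking $s-1$ to be a small multiple of $1/(\cL_0\log(|\gamma|+3))$ proves the claim.
\end{proof}

\section{The case of one or two elliptic curves}\label{sec:main}

We now return to the ground field. For $\frakp\nmid N$, let $\theta_\frakp\in[0,\pi]^r$ be the vector of Frobenius angles of $E_1,\dots,E_r$. A \emph{box} is a product of closed subintervals of $[0,\pi]$. We write $\mu$ for the product of $r$ copies of $\mu_{\ST}$, and for a box $I$ we put
\[
\pi_I(x)=\#\{\frakp\nmid N:\Norm(\frakp)\le x,\ \theta_\frakp\in I\}.
\]
By the \emph{automorphic Riemann hypothesis} we mean the Riemann hypothesis for Rankin--Selberg $L$-functions of pairs of unitary cuspidal representations over CM fields. This includes the standard $L$-functions and the Dedekind zeta functions of these fields.

\begin{theorem}\label{T:main}
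Let $K$ be an imaginary CM field and let $r\in\{1,2\}$. Let $E_1,\dots,E_r$ be elliptic curves over $K$ without complex multiplication, not isogenous over $\overline\QQ$ if $r=2$, and let $N$ be the product of the norms of their conductors. Let $M$ be $n$-admissible, and put
\[
\cL=\exp(CM^6\log M)\log2N
\]
for a sufficiently large constant $C$ depending only on $K$. Then for every box $I$,
\[
\pi_I(x)=\left(\mu(I)+O(1/n)\right)\Li(x)
\]
whenever $\log x\ge\cL(\log\cL)^2$. Under the automorphic Riemann hypothesis, this holds whenever $x\ge\cL^2$. The implied constant depends only on $K$.
\end{theorem}

The proof uses one more result from the literature. It is contained in the main theorem of \cite{liu}. The earlier result of \cite{ct}, with $31/32$ in place of $7/8$, would serve equally well.

\begin{theorem}[Liu]\label{T:quasi}
The Dedekind zeta function of a number field has no zero with $\Real(s)>7/8$.
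\end{theorem}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Take $d$ and $\mathcal F$ from Theorem~\ref{T:fields}. We may assume $\cL\ge d^3\cL_0$. Choose a smooth function $\phi$ with $0\le\phi\le1$, supported in $[1/d,1+1/d]$, equal to $1$ on $[2/d,1]$, and satisfying $\phi''=O(d^2)$. Its Mellin transform satisfies $\tilde\phi(1)=1+O(1/d)$, and $\tilde\phi(s)=O(d(1+|s|)^{-2})$ for $-1/4\le\Real(s)\le2$. For a function $f$ on the primes of $K$, put
\[
\langle f\rangle=\frac1x\sum_{\frakp\nmid N}f(\frakp)\,\phi(\Norm(\frakp)/x)\log\Norm(\frakp).
\]
We regard a function on $[0,\pi]^r$ as a function of $\frakp$ by evaluating it at $\theta_\frakp$.

Let $\nu_F(\frakp)$ be the number of primes of $F$ of residue degree $1$ over $\frakp$. We claim that for $F,F'\in\mathcal F$, and for $\bm\ne0$ with all $m_i\le n$,
\begin{equation}\label{eq:means}
\begin{aligned}
\langle1\rangle&=1+O(1/d),&\qquad\langle\nu_F\nu_{F'}\rangle&=1+\mathbf 1_{F=F'}+O(1/d),\\
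\langle\nu_F\rangle&=1+O(1/d),&\qquad\langle\nu_F\chi_\bm\rangle&=O(1/d).
\end{aligned}
\end{equation}
These four sums correspond to the logarithmic derivatives of $\zeta_K$, $\zeta_{F\otimes_KF'}$, $\zeta_F$ and $L_F(s,\chi_\bm)$. The terms of those Dirichlet series whose norm is not a prime number contribute $O(d^3x^{1/2})$. The remaining terms at primes dividing $N\disc F\disc F'$ contribute $O(d^3\log|N\disc F\disc F'|)$. Both are $O(\cL_0x^{1/2})$, if the constant in $\cL_0$ was taken large enough.

Shift the contour to $\Real(s)=-1/4$, as in \cite[\S5.5]{ik}. Each left side of \eqref{eq:means} is then
\[
a\tilde\phi(1)-\sum_\rho\tilde\phi(\rho)x^{\rho-1}+O(d\cL_0x^{-1/2}),
\]
where $a$ is the order of the pole at $1$ and $\rho$ runs over the nontrivial zeros. By Theorem~\ref{T:fields}(b), the algebra $F\otimes_KF'$ is a field if $F\ne F'$, and a product of two fields if $F=F'$. This accounts for the main terms.

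There are $O(\cL_0\log(|t|+3))$ zeros with imaginary part in $[t,t+1]$. By Theorem~\ref{T:quasi} and Lemma~\ref{L:zerofree}, the sum over zeros is
\[
O\left(d\cL_0\left(x^{-1/8}+\exp\big(-c\sqrt{(\log x)/\cL_0}\,\big)\right)\right).
\]
Under the automorphic Riemann hypothesis it is $O(d\cL_0x^{-1/2})$. In the respective ranges of $x$, these bounds are $O(1/d)$. This proves \eqref{eq:means}.

Let $\nu$ be the average of $\nu_F$ over $F\in\mathcal F$. Expanding the square and using \eqref{eq:means}, we find
\[
\langle(\nu-1)^2\rangle=\frac1{\#\mathcal F}+O(1/d)=O(1/d).
\]
The Cauchy--Schwarz inequality now gives
\begin{equation}\label{eq:descent}
|\langle\chi_\bm\rangle|\le|\langle\nu\chi_\bm\rangle|+\chi_\bm(1)\langle1\rangle^{1/2}\langle(\nu-1)^2\rangle^{1/2}=O(n^2d^{-1/2}).
\end{equation}
This is the required estimate over $K$.

For each side of the box $I$, take Selberg's trigonometric majorant of degree $n$ \cite[Chapter~1]{montgomery}, and add to it its reflection under $\theta\mapsto-\theta$. The product of these functions majorizes $\mathbf 1_I$. It has the form $\sum_{m_i\le n}c_\bm\chi_\bm$, with $c_\bm=O(1)$ and $c_0=\mu(I)+O(1/n)$. Since $d\ge\exp(M^5)$, \eqref{eq:descent} yields
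\[
\langle\mathbf 1_I\rangle\le\mu(I)+O(1/n)+O(n^4d^{-1/2})=\mu(I)+O(1/n).
\]
The complement of $I$ is covered by at most four boxes of total measure $1-\mu(I)$. Applying the upper bound to these gives $\langle\mathbf 1_I\rangle=\mu(I)+O(1/n)$.

Finally, the estimates of Chebyshev and Brun--Titchmarsh allow us to remove the weights:
\[
\pi_I(x)=\left(\langle\mathbf 1_I\rangle+O(1/d)+O(1/\log x)\right)\Li(x).
\]
As $\log x\ge\log d\ge n$, the theorem follows.
\end{proof}

For fixed curves, optimizing $n$ gives the bounds stated in the introduction.

\begin{cor}\label{C:rate}
Let $K,E_1,\dots,E_r$ be as in Theorem~\ref{T:main}. For all boxes $I$ and all $x\ge16$,
\[
\pi_I(x)=\left(\mu(I)+O\big((\log\log x)^{-1/(6r+7)}\big)\right)\Li(x).
\]
Under the automorphic Riemann hypothesis, $\log\log x$ may be replaced by $\log x$. The implied constants depend on $K$ and the curves, but not on $I$.
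\end{cor}

\begin{proof}
By Lemma~\ref{L:admissible}, we can arrange $\log\cL=O(n^{6r+6}\log2n)$. For large $x$, Theorem~\ref{T:main} therefore applies with $n=\lfloor(\log\log x)^{1/(6r+7)}\rfloor$. In the conditional case it applies with $n=\lfloor(\log x)^{1/(6r+7)}\rfloor$.
\end{proof}

Choosing $n$ instead to be a large multiple of $1/\mu(I)$, we obtain a bound for the first prime with prescribed angles.

\begin{cor}\label{C:least}
Let $K,E_1,\dots,E_r$ be as in Theorem~\ref{T:main}, and let $I$ be a box with $\mu(I)>0$. There is a prime $\frakp\nmid N$ with $\theta_\frakp\in I$ and
\[
\log\log(3\Norm(\frakp))=O\big(\mu(I)^{-(6r+7)}\big).
\]
Under the automorphic Riemann hypothesis, the same bound holds for $\log\Norm(\frakp)$. The implied constants depend on $K$ and the curves.
\end{cor}

\begin{remark}
One can also fix $K$ and a box $I$ of positive measure, and let the curves vary. Fix $n$ large in terms of $K$ and $I$, and consider curves for which some $n$-admissible $M$ lies below a given bound. Under the automorphic Riemann hypothesis, Theorem~\ref{T:main} gives a prime with $\theta_\frakp\in I$ and
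\[
\Norm(\frakp)=O((\log2N)^2).
\]
The box $[0,\pi/3]\times[2\pi/3,\pi]$ corresponds to the problem of opposite signs considered in \cite{bk}.
\end{remark}

\section{Notes on the method}\label{sec:notes}

We close with two comments on the inputs and the limits of the proof.

\begin{remark}\label{R:stark}
Theorem~\ref{T:quasi} was used only for the zeta functions in \eqref{eq:means}. These have the classical zero-free region, of the shape in Lemma~\ref{L:zerofree}, apart from at most one real zero $\beta$ for each field. Stark's bound \cite{stark} gives $1-\beta\ge\exp(-Cd\cL_0)$. Thus, without Theorem~\ref{T:quasi}, the proof of Theorem~\ref{T:main} goes through for $\log x\ge\exp(\cL)$. The unconditional part of Corollary~\ref{C:rate} then holds with $\log\log\log x$ in place of $\log\log x$.
\end{remark}

\begin{remark}
Our bounds fall short, by one exponential, of those available when the symmetric powers are automorphic over the ground field. The loss occurs in Proposition~\ref{P:real}. A holomorphic differential on $Y$ can be exponentially small on a real arc, so our argument needs exponentially many real points to reach a prescribed divisor class. The conditions at the finite places, the heights in Lemma~\ref{L:basis} and the descent in \eqref{eq:descent} cost only powers of $M$ and $d$. A version of Theorem~\ref{T:fields} with $d$ a large power of $M$ would give a saving of a power of $\log x$ unconditionally, and of a power of $x$ under the automorphic Riemann hypothesis. We do not know whether such fields exist.
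\end{remark}

\end{document}
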